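# Global weak solutions of the incompressible porous media equation and the Muskat problem for arbitrary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible porous media equation has a global weak solution for every bounded initial density, in every dimension $d\ge2$. On domains without boundary, the same holds for every density in $L^p$ with $p\ge 2$. The solutions are strongly continuous in time. Two-valued data give solutions that are two-valued at every time. Thus the equal-viscosity Muskat problem without surface tension has a global weak solution for every measurable initial configuration. The proof uses a flux-limited diffusion and an entropy estimate like that of Ibrahim, Jazar and Monneau to construct a global subsolution, to which convex integration is then applied.

## 1. Introduction

Let $d\ge2$, and let the unit vector $g$ be the direction of gravity. The incompressible porous media equation (IPM) is
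$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad v=-\nabla\pi+\rho g,\qquad \operatorname{div}v=0 .$$
When $\rho$ takes two values, this is the Muskat problem with equal viscosities and no surface tension. We consider three settings, with $\mathbb T=\mathbb R/\mathbb Z$.

- **(A)** $\Omega\subset\mathbb R^d$ is a bounded Lipschitz domain and $\rho_0\in L^\infty$.
- **(B)** $\Omega=\mathbb T^{d'}\times\mathbb R^{d-d'}$ with $0\le d'\le d$, and $\rho_0\in L^\infty$.
- **(C)** $\Omega$ is as in (B), and $\rho_0\in L^p$ with $2\le p<\infty$.

In (A), *Darcy's law* means that $v$ is the $L^2$ projection of $\rho g$ onto $(\nabla H^1(\Omega))^\perp$. In (B) and (C), it means that $\operatorname{div}v=0$ and $\operatorname{curl}(v-\rho g)=0$, with $v\in BMO(\mathbb R^d)$ in (B) and $v\in L^p(\Omega)$ in (C). By Liouville's theorem this determines $v$, except for a Galilean constant in (B) and on $\mathbb T^d$.

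For functions of $x$, "loc" refers to bounded subsets of $\Omega$. A *global weak solution* is a pair $\rho,v\in L^\infty(0,\infty;L^2_{\rm loc})$ that obeys Darcy's law at each time and satisfies, with $m=\rho v$,
$$\int_0^\infty\!\!\int_\Omega(\rho\,\partial_t\varphi+m\cdot\nabla\varphi)+\int_\Omega\rho_0\,\varphi(0)=0\qquad\text{for all }\varphi\in C_c^\infty([0,\infty)\times\overline\Omega).\tag{1}$$

**Theorem.** *In each of (A), (B), (C), every $\rho_0$ admits a global weak solution with $\rho\in C([0,\infty);L^2_{\rm loc})$, $\rho(0)=\rho_0$, and the following properties.*

1. *In (A) and (B), $\operatorname{ess\,inf}\rho_0\le\rho\le\operatorname{ess\,sup}\rho_0$.*
2. *In (A) and (B), if $\rho_0$ takes only two values, then for every $t\ge0$ the function $\rho(t)$ takes only these values, almost everywhere.*
3. *In (C), for any prescribed $\epsilon>0$, one can arrange $\|\rho(t)\|_p\le(1+\epsilon)\|\rho_0\|_p$ for all $t$.*

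In case 2 the solution is automatically renormalized, but the two phases are only measurable sets and may mix. We do not claim uniqueness, agreement with classical solutions, or renormalization for general data.

### Previous results

For the surface quasi-geostrophic equation, Resnick [18] obtained global weak solutions from $L^2$ data by using the oddness of the multiplier. The IPM multiplier is even, and weak limits of solutions need not be solutions [7, 14, 19]. Isett and Vicol [14] constructed global weak solutions from *smooth* periodic data. Park [17, §1.1] records that global existence for $L^p$ data was unavailable. Recent preprints [9, 20] show that smooth solutions can blow up.

For two-phase data, the known results are as follows.

- Stable graph interfaces have global solutions under smallness, slope or monotonicity conditions; see for example [6, 8, 12].
- Székelyhidi [19] computed the relaxation of IPM and constructed mixing solutions for the flat unstable interface.
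- Castro, Córdoba and Faraco [2] treated unstable $H^5$ graphs, and Förster and Székelyhidi [13] treated $C^{3,\alpha}$ graphs. Castro, Faraco and Mengual [4] treated bubbles and turned interfaces. Castro, Faraco and Gebhard [3] solved Otto's macroscopic equation [16] for analytic graphs. These results are two-dimensional and local in time.

The Theorem removes the restrictions on time, dimension, regularity and geometry. To my knowledge, it is the first global existence theorem for arbitrary two-phase data and the first for arbitrary $L^2$ data.

Demmel and Wiedemann [11] recently obtained admissible Euler solutions for all $L^2$ data. They use convex combinations and mollifications of subsolutions. The relaxed IPM constraint is not convex, and it degenerates in the pure phases, so that argument does not carry over directly.

### Method

Ibrahim, Jazar and Monneau [15] study two dislocation densities $\theta^\pm$, driven in opposite directions by a gradient-dependent *back stress*. The back stress dissipates $\sum_\pm\theta^\pm\log\theta^\pm$. Together with an interior estimate, this gives compactness for a parabolic regularization.

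IPM has no back stress, but its relaxation has room for one. If $\theta^+=\theta$ and $\theta^-=1-\theta$ are the phase fractions, the relaxation [19] allows every flux
$$\theta v+\theta^+\theta^-w,\qquad |w-g/2|<1/2 .$$
We take $w$ to be $g/2$ plus a flux-limited diffusion term, which we call a back stress by analogy. The same entropy then gives compactness. Its truncations give continuity at almost every mixed point (§3).

Next we smooth the solution near these points. Smoothing afterwards would destroy Darcy's law. We therefore let the smoothed density generate the velocity, and find the solution and the smoothing region together by a fixed point (§§4–5). Convex integration completes the proof (§§6–7).

The iteration in §3 is De Giorgi's; compare [5] for the total variation flow. The filter combines de Rham's regularization of currents with Leray's idea of smoothing the advecting field. Section 6 adapts [7, 10, 19] and is proved in full.

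## 2. Notation

Write $\Sigma=(0,\infty)\times\Omega$ and $X=(t,x)$. Let $E_t$ denote a time slice of $E\subset\Sigma$. A *cylinder* is a set $Q_r(X)=(t-r,t+r)\times B_r(x)$ with $r<1/2$. We write $\lambda Q$ for its concentric dilate and $(u)_Q$ for the mean of $u$ on it. Local statements on $\Sigma$ refer to compact subsets.

Constant data are trivial. In (A) and (B), an affine change of density and a rescaling of time let us assume $\operatorname{ess\,inf}\rho_0=0$ and $\operatorname{ess\,sup}\rho_0=1$. Define:

| | $I$ | $I_n$ | $a(s)$ | $K(s)$ |
|---|---|---|---|---|
| (A), (B) | $[0,1]$ | $[0,1]$ | $s(1-s)$ | $[0,1]$ |
| (C) | $\mathbb R$ | $[-n,n]$ | $s^2$ | $[-2\lvert s\rvert,2\lvert s\rvert]$ |

Put $\omega(s)=a(s)/(1+|s|)\le|s|$. For two-valued data in (A) and (B), let $\gamma\equiv1$. Otherwise let $\gamma(t)=\gamma_0\min(t,1)$ with $0<\gamma_0\le1$. In all cases
$$\gamma(0)\,a(\rho_0)=0.\tag{2}$$

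In (A), let $\Omega_n=\Omega$. Otherwise let $\Omega_n=\mathbb T^{d'}\times(\mathbb R/2n\mathbb Z)^{d-d'}$. In local statements we identify it with $\mathbb T^{d'}\times(-n,n)^{d-d'}\subset\Omega$.

Let $Vu$ and $V_nu$ be the Darcy velocities of $u$ on $\Omega$ and $\Omega_n$. We normalize them to have zero mean on the unit cube in (B), and zero mean on any torus in (C). We use three standard facts.

**(V1)** These operators are bounded on $L^2$ in (A), from $L^\infty$ to $BMO$ in (B), and on each $L^q$, $1<q<\infty$, in (C). By scaling, the bounds are uniform in $n$.

**(V2)** Let $\mathbb P$ be the Leray projector on $\mathbb R^d$, let $B\subset\Omega$ be a ball and let $c\in\mathbb R$. Then $Vu-\mathbb P(1_B(u-c)g)$ is divergence-free and curl-free in $B$, hence harmonic there.

**(V3)** Suppose $u_n\rightharpoonup u$ in $L^2_{\rm loc}$, with $u_n$ bounded in $L^\infty$ in (A), (B), or in $L^p$ in (C). Then $V_nu_n\rightharpoonup Vu$ in $L^2_{\rm loc}$, and likewise with $V$ in place of $V_n$. This follows from (V1) and uniqueness.

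## 3. The back-stress equation

Let $Z(\xi)=\xi/\sqrt{1+|\xi|^2}$. This map is monotone and Lipschitz, with $|Z|\le1$ and $Z(\xi)\cdot\xi\ge(|\xi|-1)_+$. Set
$$\mathcal H_n=L^2(0,n;H^1(\Omega_n))\cap H^1(0,n;H^1(\Omega_n)^*).$$

An *approximate solution of level $n$* consists of an $I_n$-valued $\theta_n\in\mathcal H_n$ and a measurable $\bar\rho_n\in K(\theta_n)$ such that
$$\partial_t\theta_n+\operatorname{div}(\theta_nv_n+f_n)=\tfrac1n\Delta\theta_n,\tag{3}$$
$$v_n=V_n\bar\rho_n,\qquad f_n=\gamma^2a(\theta_n)w_n,\qquad w_n=\tfrac12g-\tfrac14Z(\nabla\theta_n).$$
The equation is tested against all of $H^1(\Omega_n)$. The initial value is $\rho_0$ truncated to $I_n$.

We choose $\bar\rho_n$ in §4. **All estimates in this section are independent of that choice.**

Let $\eta\in C^{1,1}(I_n)$ be convex and let $G'=a\eta''$. Let $\zeta\ge0$ be smooth, and vanishing near $\partial\Omega$ in (A). Test (3) with $\zeta\eta'(\theta_n)$. Since $\operatorname{div}v_n=0$, transport contributes $\int\eta\,v_n\cdot\nabla\zeta$. The term $\frac12\gamma^2\int\zeta\, g\cdot\nabla G$ is integrated by parts. Dropping the viscous dissipation gives
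$$\frac d{dt}\int\zeta\eta+\frac{\gamma^2}4\int\zeta\,(|\nabla G|-G')_+\le\int\eta\,\big(\partial_t\zeta+v_n\cdot\nabla\zeta+\tfrac1n\Delta\zeta\big)+\int\big(|G|+a|\eta'|\big)|\nabla\zeta|.\tag{4}$$
Here $\eta,\eta',G,G',a$ are evaluated at $\theta_n$.

**Lemma 1.** *The functions $\theta_n,v_n$ are bounded in $L^\infty(0,n;L^2_{\rm loc})$. For every $q<\infty$ they are bounded in $L^\infty_tL^q_x$, locally in $\Sigma$. In (C), $\|\theta_n(t)\|_p\le\|\rho_0\|_p$, and the $L^q$ bounds for $q\ge p$ are global in space.*

*Proof.* In (A) and (B), use $0\le\theta_n,\bar\rho_n\le1$ with (V1) and (V2).

In (C), take $\zeta=1$ and $\eta=|s|^q$ in (4). The choice $q=p$ gives the $L^p$ bound. For $q>p$, put $y=\|\theta_n\|_q^q$ and $u=|\theta_n|^{q+1}$. Then
$$y'\le\gamma^2(Cy-c\|\nabla u\|_1).$$
Let $q^*=(q+1)d/(d-1)$. Sobolev's inequality, summed over unit cubes, gives
$$\|\theta_n\|_{q^*}^{q+1}\le C\|\nabla u\|_1+C\|\theta_n\|_{q+1}^{q+1}.$$
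Interpolating $L^q$ and $L^{q+1}$ between $L^p$ and $L^{q^*}$ yields $\|\nabla u\|_1\ge cy^{1+1/q}-C$. Hence $y'\le\gamma^2(C-cy^{1+1/q})$, and
$$y(t)\le C+C\Big(\int_0^t\gamma^2\Big)^{-q}.$$
The velocity bounds follow from (V1) and $|\bar\rho_n|\le2|\theta_n|$. ∎

**Lemma 2.** *Along a subsequence, $\theta_n\to\theta$ in $L^q_{\rm loc}(\Sigma)$ for all $q<\infty$, and $\theta_n(t)\rightharpoonup\theta(t)$ in $L^2_{\rm loc}$ for every $t$. Moreover $\theta\in C([0,\infty);L^2_{\rm loc})$ and $\theta(0)=\rho_0$.*

*Proof.* By (3), the maps $t\mapsto\int\theta_n\varphi$ are uniformly Lipschitz for each $\varphi\in C_c^\infty(\Omega)$. This gives weak convergence at every time to a weakly continuous $\theta$ with $\theta(0)=\rho_0$.

Use (4) with $\eta_\delta''=1/\max(a,\delta)$. In (A) and (B) this is a truncation of the entropy $s\log s+(1-s)\log(1-s)$. With $G_\delta(0)=0$, we have $\sup_I|G_\delta(s)-s|\to0$ as $\delta\to0$.

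Fix a ball $B$ with $2B\Subset\Omega$ and a compact interval $J\subset(0,\infty)$. By (4) and Lemma 1, the functions $D_{n,\delta}(t)=\|\nabla G_\delta(\theta_n(t))\|_{L^1(2B)}$ satisfy $\int_JD_{n,\delta}\le C_\delta$. For a spatial mollifier $\kappa_h$,
$$\|\theta_n(t)-\kappa_h*\theta_n(t)\|_{L^1(B)}\le o_\delta(1)+hD_{n,\delta}(t).\tag{5}$$
For fixed $h$, $\kappa_h*\theta_n$ converges pointwise and boundedly. Letting $n\to\infty$, then $h\to0$, then $\delta\to0$ proves convergence in $L^1(J\times B)$. Lemma 1 upgrades it to $L^q$.

It remains to prove strong continuity. Inequality (5) passes to $\theta$, with $D_\delta=\liminf_nD_{n,\delta}\in L^1(J)$. Equation (3) gives
$$\|\kappa_h*(\theta(t)-\theta(t_0))\|_{L^1(B)}\le C|t-t_0|/h.$$
For $t_0$ in the interior of $J$, take $h=Rr$ and average in time:
$$\frac1r\int_{t_0-r}^{t_0}\|\theta(t)-\theta(t_0)\|_{L^1(B)}\,dt\le o_\delta(1)+R\int_{t_0-r}^{t_0}D_\delta+\frac CR+\|\kappa_{Rr}*\theta(t_0)-\theta(t_0)\|_{L^1(B)}.$$
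Since $R$ and $\delta$ are arbitrary, the left side tends to zero with $r$.

Let $0\le\zeta\in C_c^\infty(B)$ and $e(t)=\int\zeta\theta(t)^2$. By (4) with $\eta=s^2$ and weak lower semicontinuity,
$$e(t)\le e(s)+C(t-s)\quad\text{for a.e. }s\in J\text{ and every }t\in J\text{ with }t>s .$$
We can choose such times $s\uparrow t_0$ with $\theta(s)\to\theta(t_0)$ in $L^1(B)$, hence in $L^2(B)$. Thus $\limsup_{t\to t_0}e(t)\le e(t_0)$. With weak continuity, this gives strong continuity at $t_0$.

At $t_0=0$, use the same inequality with $s=0$ in (A) and (B). In (C), use $\|\theta(t)\|_p\le\|\rho_0\|_p$ and uniform convexity. ∎

Put $H_n=1+\theta_n^2+|v_n|^2$.

**Lemma 3.** *Suppose $a>0$ on $[c-2\delta,c+2\delta]\subset I$, and let $\gamma_*,\Lambda>0$. There is $\varepsilon=\varepsilon(d,c,\delta,\gamma_*,\Lambda)>0$ with the following property. Let $Q\Subset(0,n)\times\Omega_n$ be a cylinder of radius $r\ge1/n$ on which $\gamma\ge\gamma_*$. If*
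$$(H_n^{d+2})_Q\le\Lambda,\qquad \big((|\theta_n-c|-\delta)_+\big)_Q\le\varepsilon,$$
*then $|\theta_n-c|\le2\delta$ a.e. in $\frac12Q$.*

*Proof.* Rescale time and space by $r$, so that $Q$ has radius one. In (4), this replaces $1/n$ by $1/(nr)\le1$ and $G'$ by $rG'\le G'$. Define
$$s_i=c+2\delta-2^{-i-1}\delta,\qquad h_i=s_{i+1}-s_i,$$
$$Q^i=(\tfrac12+2^{-i-1})Q,\qquad Y_i=|Q^i\cap\{\theta_n>s_i\}|.$$

Take $\eta''=1_{(s_i,s_{i+1})}/a$, with $\eta=G=0$ below $s_i$. Then $G(s)=\min((s-s_i)_+,h_i)$ and $0\le\eta'\le C$. Also $\eta\ge h_i^2/C$ above $s_{i+1}$.

Take $\zeta\in C_c^\infty(Q^i;[0,1])$ equal to $1$ on $Q^{i+1}$, with first and second derivatives bounded by $C4^i$. By (4) and Hölder's inequality,
$$\sup_t\int\zeta\eta+\iint|\nabla(\zeta G)|\le C4^i\iint_{Q^i\cap\{\theta_n>s_i\}}H_n\le C4^iY_i^{\frac{d+1}{d+2}}=:F_i .$$

Let $y(t)$ be the measure of the time slice of $Q^{i+1}\cap\{\theta_n>s_{i+1}\}$. The first term gives $y\le Ch_i^{-2}F_i$. Sobolev's inequality gives $h_iy^{1-1/d}\le C\int|\nabla(\zeta G)|\,dx$. Therefore
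$$Y_{i+1}=\int y\,dt\le Ch_i^{-1-2/d}F_i^{1+1/d}\le C\,32^i\,Y_i^{1+\frac1{d(d+2)}} .$$
Since $Y_0\le C\varepsilon/\delta$, we get $Y_i\to0$ if $\varepsilon$ is small. This proves the upper bound. The lower bound is symmetric. ∎

**Corollary 4.** *For every $t_0>0$ and almost every $x_0$ with $a(\theta(t_0,x_0))>0$,*
$$\|\theta-\theta(t_0,x_0)\|_{L^\infty(Q_r(t_0,x_0))}\to0\qquad\text{as }r\to0.$$

*Proof.* Along a subsequence, $H_n^{d+2}$ converges weakly-$*$ to some $\bar H$ in $L^\infty_tL^2_x$, locally in $\Sigma$. Fix a ball $B\Subset\Omega$.

By Lemma 2 and continuity of translations, the function $x_0\mapsto(|\theta-\theta(t_0,x_0)|)_{Q_r(t_0,x_0)}$ tends to zero in $L^1(B)$. It therefore tends to zero a.e. along some sequence $r_i\to0$.

The functions $x_0\mapsto(\bar H)_{Q_{r_i}(t_0,x_0)}$ are bounded in $L^1(B)$. By Fatou's lemma, their lower limit is finite a.e.

At a point with both properties, choose $\Lambda$ above this lower limit and put $c=\theta(t_0,x_0)$. For each small $\delta$, Lemma 3 applies on some $Q_{r_i}$ for all large $n$. Let $n\to\infty$. ∎

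## 4. A filter adapted to the solution

### Smoothing at a variable scale

A *scale function* is a nonnegative $\ell\in C^3$ that vanishes outside $\Sigma$ and whose derivatives of orders $0$ to $3$ have norm at most $1/4$. Nonnegativity and Taylor's formula give
$$|\nabla_{t,x}\ell|\le\sqrt\ell .\tag{6}$$

Fix $0\le\kappa\in C_c^\infty(B_1)$ with integral one. Fix a smooth nonincreasing $\beta$ on $[0,\infty)$ with $\beta(0)=1$ and $\beta=0$ on $[1,\infty)$. At $X=(t,x)$, with $\ell=\ell(X)$, write
$$\langle u\rangle=\int\kappa(y)\,u(t,x+\ell y)\,dy,\qquad \langle u\rangle_\beta=\int_0^1\!\!\int\beta(s)\kappa(y)\,u(t+\ell^2s,x+\ell y)\,dy\,ds .$$
Factors depending on $y$ may appear inside the brackets. Derivatives of $\ell$ are always evaluated at $X$. Both $\langle\cdot\rangle$ and $\langle\cdot\rangle_{-\beta'}$ are averages against probability measures.

Put $P=(1+y\cdot\nabla\ell)\,\mathrm{Id}-y\otimes\nabla\ell$. For a scalar $\theta$ and a vector field $f$, define on $\{\ell>0\}$
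$$b=\ell^2\langle Pf\rangle_\beta,\qquad S_\ell(\theta,f)=\langle(1+y\cdot\nabla\ell)\theta\rangle-\operatorname{div}b .$$
On $\{\ell=0\}$, set $S_\ell(\theta,f)=\theta$. The first term of $S_\ell$ smooths in space. The corrector $b$ will make the flux continuous in time.

Changing variables gives
$$b(t,x)=\int_t^\infty\!\!\int\beta\Big(\frac{t'-t}{\ell^2}\Big)\,\ell^{-d}\,(\kappa P)\Big(\frac{x'-x}\ell\Big)f(t',x')\,dx'\,dt' .$$
Let $N(X)$ be the mean of $|f|$ over the *box* $[t,t+\ell^2]\times B_\ell(x)$. Each spatial derivative of the kernel costs at most $C/\ell$. Hence
$$|\nabla^ib|\le C\ell^{2-i}N\quad(i=0,1,2),\tag{7}$$
$$\partial_tb=-\langle Pf\rangle+\langle Pf\rangle_{-\beta'}+e,\qquad |e|\le C\ell N .\tag{8}$$
Here $e$ collects the terms in which $\partial_t$ falls on $\ell$ or $\nabla\ell$. The functions $b$, $\nabla b$, $\langle Pf\rangle_{-\beta'}$ and $e$ are space-time kernel integrals, and are continuous on $\{\ell>0\}$.

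**Lemma 5.** *Let $\ell_i\to\ell$ in $C^3$ be scale functions. Suppose $\theta_i\to\theta$ in $L^1_{\rm loc}(\Sigma)$, and $f_i\rightharpoonup f$ weakly-$*$ in $L^\infty_tL^{2d}_x$, locally in $\Sigma$. Then $S_{\ell_i}(\theta_i,f_i)\to S_\ell(\theta,f)$ in $L^1_{\rm loc}(\Sigma)$.*

*Proof.* We have $\ell_i\le\frac14\min(1,\operatorname{dist}(\cdot,\partial\Sigma))$. So the boxes based in a compact subset of $\Sigma$ stay in another compact subset.

The factor $1+y\cdot\nabla\ell_i$ is the Jacobian of the diffeomorphism $x\mapsto x+\ell_iy$. Thus the first term of $S_{\ell_i}$ is uniformly bounded as an operator on $L^1_{\rm loc}$. It converges on continuous functions, and hence in general.

For the second term, $N_i\le C\ell_i^{-1/2}$ locally, so $|\nabla b_i|\le C\ell_i^{1/2}$. This tends to zero where $\ell=0$. Where $\ell>0$, weak convergence gives $b_i\to b$ pointwise, and the bound on $\nabla^2b_i$ then gives $\nabla b_i\to\nabla b$. Dominated convergence concludes the proof. ∎

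### Choice of the scale

Enumerate all pairs $(Q_j,c_j)$ in which:

- $Q_j$ is a cylinder with rational centre and rational radius less than $1/8$, and $4Q_j\Subset\Sigma$;
- $c_j\in I\cap\mathbb Q$ and $a(c_j)>0$.

For a small constant $\varepsilon_0\le1/100$, set
$$\delta_j=\varepsilon_0\,\omega(c_j)\inf_{4Q_j}\gamma^2 .$$
If $|s-c_j|\le3\delta_j$, then $s\in I$ and
$$\omega(s)\ge\tfrac12\omega(c_j),\qquad |a(s)-a(c_j)|\le9(1+|c_j|)\delta_j .\tag{9}$$

Let $\varepsilon_j$ be given by Lemma 3 for $4Q_j,c_j,\delta_j$, with $\Lambda$ supplied by Lemma 1. Choose a smooth $\chi_j\ge0$ with $\{\chi_j>0\}=Q_j$ and $\|\chi_j\|_{C^3}\le1$. Define
$$\tau_j[u]=\Big(1-\varepsilon_j^{-1}\big((|u-c_j|-\delta_j)_+\big)_{4Q_j}\Big)_+,\qquad \ell[u]=\sum_j\sigma_j\tau_j[u]\chi_j ,$$
where $0<\sigma_1\le1/8$ and $0<\sigma_{j+1}\le\sigma_j/2$. Then $\ell[u]$ is a scale function, and it depends continuously on $u\in L^1_{\rm loc}(\Sigma)$.

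In §5 we take $\varepsilon_0$ small in terms of $d,\kappa,\beta$. We then take each $\sigma_j$ small in terms of $Q_j,c_j,\delta_j$ and the bounds of Lemma 1. Those bounds hold for every approximate solution, so these choices are not circular.

Let $\ell_n[u]$ be the partial sum over those $j\le n$ with $4Q_j\Subset(0,n)\times\Omega_n$. Let $\Pi(s,\cdot)$ be the projection of $\mathbb R$ onto $K(s)$.

**Lemma 6.** *For every $n$ there is an approximate solution with*
$$\bar\rho_n=\Pi\big(\theta_n,\,S_{\ell_n[\theta_n]}(\theta_n,f_n)\big).$$

*Proof.* Let $\mathcal W=\{w:|w-g/2|\le1/4\}$, with the weak topology of $L^2((0,n)\times\Omega_n)$. Given $u\in L^2$ and $w\in\mathcal W$, let $\hat u$ be the truncation of $u$ to $I_n$. Put
$$v=V_n\,\Pi\big(\hat u,\,S_{\ell_n[\hat u]}(\hat u,\gamma^2a(\hat u)w)\big).$$
Solve, with the prescribed initial value and zero total boundary flux,
$$\partial_t\theta-\operatorname{div}\Big(\tfrac1n\nabla\theta+\tfrac14\gamma^2a(\hat u)Z(\nabla\theta)\Big)=-\operatorname{div}\Big(\hat uv+\tfrac12\gamma^2a(\hat u)g\Big).$$
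The flux on the left is Lipschitz and strongly monotone in $\nabla\theta$. The flux on the right is bounded in $L^2$. By the theory of monotone parabolic equations [1, Ch. 2], there is a unique solution. It lies in a closed ball $\mathcal B\subset\mathcal H_n$ independent of $(u,w)$. By the Aubin–Lions lemma, $\mathcal B$ is compact in $L^2$.

The map $(u,w)\mapsto(\theta,\frac12g-\frac14Z(\nabla\theta))$ is continuous on the compact, convex, metrizable set $\mathcal B\times\mathcal W$. Indeed, along a convergent sequence, Lemma 5 and boundedness give strong $L^2$ convergence of $v$, $\hat uv$ and $a(\hat u)$. Testing the difference of two equations with the difference of their solutions then gives convergence in $L^2_tH^1_x$.

The Schauder–Tychonoff theorem gives a fixed point. It remains to show that its $\theta$ takes values in $I_n$. Test with $(\theta-M)_+$, where $M=\max I_n$. On $\{\theta>M\}$ we have $\hat u=M$, so the transport term vanishes. The gravity term vanishes because $a(M)=0$ in (A) and (B), and by periodicity in (C). The diffusion terms have a good sign, so $\theta\le M$. The lower bound is identical. ∎

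### The limit

Apply Lemma 2 to these solutions, and pass to a subsequence with $w_n\rightharpoonup w$ weakly-$*$. Define
$$f=\gamma^2a(\theta)w,\qquad \ell=\ell[\theta],\qquad \bar\rho=\Pi(\theta,S_\ell(\theta,f)),\qquad \bar v=V\bar\rho,\qquad m=\theta\bar v+f .$$
Then $|w-g/2|\le1/4$, $f_n\rightharpoonup f$, and $\ell_n[\theta_n]\to\ell$ in $C^3$. Lemma 5 and (V3) give $\bar\rho_n\to\bar\rho$ and $v_n\rightharpoonup\bar v$. The bounds of Lemma 1 hold for $\theta,\bar\rho,\bar v$ on every time slice.

The pair $(\theta,m)$ satisfies (1). Two points in this passage to the limit need comment.

- The fluxes $\theta_nv_n+f_n$ are bounded in $L^\infty_tL^1_{\rm loc}$. Hence a short initial time interval contributes uniformly little.
- In (B) and (C), the viscous term is moved onto the test function. In (A), testing (3) with $\theta_n$ bounds $n^{-1}\nabla\theta_n$ in $L^2((0,T)\times\Omega)$. This field tends to zero in distributions, hence weakly in $L^2$.

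Finally, Lemma 3 and strong convergence give
$$\tau_j[\theta]>0\quad\Longrightarrow\quad|\theta-c_j|\le2\delta_j\ \text{ in }2Q_j .\tag{10}$$
By time continuity, this holds a.e. on every time slice.

## 5. The subsolution

Let $U=\{\ell>0\}$. Set $\bar m=m$ outside $U$, and in $U$ set
$$\bar m=\langle Pm\rangle-\partial_t\ell\,\langle y\theta\rangle+\partial_tb .$$

**Proposition 7.**

(a) *For every $t>0$, $a(\bar\rho(t))=0$ a.e. outside $U_t$. Also $\bar m=\bar\rho\bar v$ a.e. outside $U$.*

(b) *The pair $(\bar\rho,\bar m)$ satisfies (1). Moreover $\bar\rho\in C([0,\infty);L^2_{\rm loc})$ and $|\bar\rho-\theta|\le\gamma^2\omega(\theta)$.*

(c) *The fields $\bar\rho,\bar v,\bar m$ are continuous in $U$, and there*
$$\big|2(\bar m-\bar\rho\bar v)-\gamma^2a(\bar\rho)g\big|<\gamma^2a(\bar\rho).\tag{11}$$

*Proof.* **Step 1: $U$ contains almost every mixed point of every slice.** Let $X_0=(t_0,x_0)$ be as in Corollary 4. Choose pairs $(Q_j,c_j)$ with $Q_j\ni X_0$ shrinking to $X_0$ and $c_j\to\theta(X_0)$. Then $\delta_j\to\varepsilon_0\gamma(t_0)^2\omega(\theta(X_0))>0$. Eventually $|\theta-c_j|\le\delta_j$ on $4Q_j$, so $\tau_j[\theta]=1$ and $X_0\in U$. Outside $U$ we have $\bar\rho=\theta$, and $f=0$ wherever $a(\theta)=0$. This proves (a).

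**Step 2: the density.** Fix $X=(t,x)\in U$. Let $j$ be the least index with $\tau_j[\theta]\chi_j(X)>0$. Write
$$c=c_j,\qquad\delta=\delta_j,\qquad l=\ell(X)\le2\sigma_j,\qquad R=\sqrt l .$$
In Steps 2–4, $C$ depends only on $d,\kappa,\beta$. The constant $C_j$ may also depend on $Q_j,c_j,\delta_j$ and the bounds of Lemma 1. Balls are centred at $x$ and lie in the slice at time $t$.

By (6), $\ell\le4l$ on $B_R$. The Lipschitz bound gives $\ell\ge l/4$ on $B_{3l}$. For small $\sigma_j$, we have $3l\le R$, and all boxes based in $B_R$ lie in $2Q_j$. There (10) holds and $|f|\le C_j$. By (6) and (7),
$$|S_\ell(\theta,f)-\langle\theta\rangle|\le C_j\sqrt l\le\delta\quad\text{on }B_R .\tag{12}$$
Thus $S_\ell(\theta,f)$ is within $3\delta$ of $c$, and the projection $\Pi$ is inactive. Differentiating the kernels, and using $\langle\theta\rangle-c=\langle\theta-c\rangle$, we obtain
$$|\bar\rho-c|\le3\delta\ \text{ on }B_R,\qquad l|\nabla\bar\rho|\le C\delta+C_j\sqrt l\le C\delta\ \text{ on }B_{3l}.\tag{13}$$

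In particular, $\bar\rho=S_\ell(\theta,f)$. It is continuous in $U$, and locally uniformly Lipschitz in $x$ there. By (9), $|\bar\rho-\theta|\le5\delta\le\gamma^2\omega(\theta)$.

Now let $t\to t_0\ge0$. On $U_{t_0}$, $\bar\rho(t)$ converges pointwise. Outside $U_{t_0}$, the bound $\gamma^2\omega(\theta)$ tends to zero in $L^2_{\rm loc}$, by Step 1, (2) and Lemma 2. Since $|\bar\rho|\le2|\theta|$, it follows that $\bar\rho\in C([0,\infty);L^2_{\rm loc})$.

**Step 3: the velocity.** By (V3), $\bar v$ is weakly continuous in time. By (V2) and Schauder estimates, it is locally uniformly Hölder in $x$ on $U$. Hence it is continuous in $U$.

At time $t$, write $\bar v=\mathbb P(1_{B_R}(\bar\rho-c)g)+h$. The function $h$ is harmonic in $B_R$, with $\|h\|_{L^{2d}(B_R)}\le C_j$. So
$$\operatorname{osc}_{B_l}h\le C_j\,lR^{-3/2}=C_jl^{1/4}.$$

Split $1_{B_R}(\bar\rho-c)$ with a cutoff equal to $1$ on $B_{2l}$ and supported in $B_{3l}$. By (13), the inner part has size $C\delta$ and Lipschitz constant $C\delta/l$. Its singular integral is therefore bounded by $C\delta$. The singular integral of the outer part has gradient at most
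$$C\delta\int_{|y|>l}|y|^{-d-1}\,dy=C\delta/l$$
on $B_l$. For small $\sigma_j$, we conclude that
$$\operatorname{osc}_{B_l}\bar v\le C\delta,\qquad\sup_{B_l}|\bar v|\le C_jl^{-1/4}.\tag{14}$$
The second estimate follows from the first and the $L^{4d}$ bound.

**Step 4: the flux.** By (8), the term $\langle Pf\rangle$ cancels from $\bar m$:
$$\bar m=\langle P\theta\bar v\rangle-\partial_t\ell\,\langle y\theta\rangle+\langle Pf\rangle_{-\beta'}+e .$$
Every remaining term is continuous in $U$. By (6), (8), (12) and (14), at $X$ we have
$$\bar m-\bar\rho\bar v=\big\langle\theta\,(\bar v-\bar v(X))\big\rangle+\langle f\rangle_{-\beta'}+O(C_jl^{1/4}).$$

Put $A_0=\gamma(t)^2a(c)$, so that $(1+|c|)\delta\le\varepsilon_0A_0$. By (14), the first term on the right is at most $C\varepsilon_0A_0$. By (9), both $\gamma(t)^2a(\bar\rho(X))$ and the values of $\gamma^2a(\theta)$ on the box at $X$ are within $C\varepsilon_0A_0+C_jl^2$ of $A_0$. Since $|2w-g|\le1/2$,
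$$\big|2(\bar m-\bar\rho\bar v)-\gamma^2a(\bar\rho)g\big|-\gamma^2a(\bar\rho)\le\big(-\tfrac12+C\varepsilon_0\big)A_0+C_jl^{1/4}.$$
Fix $\varepsilon_0$ with $C\varepsilon_0\le1/4$. Since $A_0\ge\delta_j$ and $l\le2\sigma_j$, the right side is negative for small $\sigma_j$. This proves (c).

**Step 5: the conservation law.** For $|y|\le1$, the map $\Phi_y(t,x)=(t,x+\ell y)$ is a diffeomorphism that fixes every point outside $U$. Direct calculation gives
$$\det(D\Phi_y)\,(D\Phi_y)^{-1}\big[(\theta,m)\circ\Phi_y\big]=\big((1+y\cdot\nabla\ell)\,\theta\circ\Phi_y,\ \ P\,m\circ\Phi_y-\partial_t\ell\;y\,\theta\circ\Phi_y\big).$$
Testing the equation for $(\theta,m)$ with $\varphi\circ\Phi_y^{-1}$ shows that this pair satisfies (1). So does its average against $\kappa(y)\,dy$.

The pair $(\bar\rho,\bar m)$ is this average plus $1_U(-\operatorname{div}b,\partial_tb)$. By (7)–(10), in $U$ we have
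$$|b|\le C\ell^2a(\theta),\qquad|\nabla_{t,x}b|\le Ca(\theta).$$
The function $a(\theta)$ is integrable on bounded subsets of $\Sigma$. Let $\psi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $b_h=\psi(\ell/h)b$. This field vanishes near $\partial\Sigma$, so $(-\operatorname{div}b_h,\partial_tb_h)$ contributes zero to (1). Dominated convergence as $h\to0$ completes the proof of (b). ∎

## 6. Convex integration

Define continuous functions $\rho_-<\bar\rho<\rho_+$ on $U$ by
$$\rho_-=(1-\gamma)\bar\rho,\quad\rho_+=\rho_-+\gamma\quad\text{in (A), (B)};\qquad\rho_\pm=\bar\rho\pm\gamma|\bar\rho|\quad\text{in (C)}.$$
Put $A(X,r)=(r-\rho_-)(\rho_+-r)$ and $A'=\partial_rA$. Then $A(X,\bar\rho)=\gamma^2a(\bar\rho)$.

Call a state $z=(r,v,m)\in\mathbb R^{1+2d}$ *strict at $X$* if
$$|2(m-rv)-A(X,r)g|<A(X,r).$$
This condition is open in $(X,z)$. It implies $\rho_-<r<\rho_+$ and $|m-rv|\le A$. By (11), $\bar z=(\bar\rho,\bar v,\bar m)$ is strict throughout $U$.

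**Lemma 8.** *Let $z$ be strict at $X$, and let $L\ge\rho_+(X)-\rho_-(X)$. There are a unit vector $\xi$ and a direction $\hat z=(1,\,g-(g\cdot\xi)\xi,\,\hat m)$ such that $z+s\hat z$ is strict for $|s|\le A/(2L)$.*

*Proof.* Write $2(m-rv)-Ag=\mu A\nu$ with $0\le\mu<1$ and $|\nu|=1$. If $\nu\ne g$, take $\xi=(g-\nu)/|g-\nu|$. Otherwise take any unit $\xi\perp g$. In both cases $\hat v:=g-(g\cdot\xi)\xi=(g+\nu)/2$. Set
$$\hat m=v+r\hat v+\tfrac12A'(g+\mu\nu).$$
Write $z+s\hat z=(r_s,v_s,m_s)$ and $A_s=A(X,r_s)=A+A's-s^2$. Expanding,
$$2(m_s-r_sv_s)-A_sg=\big(\mu A_s-(1-\mu)s^2\big)\nu .$$
The state is therefore strict whenever $s^2<A_s$. We have $|A'|\le L$ and $A\le L^2/4$. So for $|s|\le A/(2L)$,
$$A_s-s^2\ge A-A/2-A/8>0 .\qquad∎$$

For a scalar $\psi$ and an antisymmetric matrix field $W$, both smooth and compactly supported, define
$$\mathcal L(\psi,W)=\big(\Delta\psi,\ \ g\Delta\psi-\nabla(g\cdot\nabla\psi),\ \ -\nabla\partial_t\psi+\operatorname{div}W\big).$$
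Any such triple $(\tilde r,\tilde v,\tilde m)$ satisfies $\partial_t\tilde r+\operatorname{div}\tilde m=0$ and $\tilde v=\mathbb P(\tilde rg)$. In particular $\|\tilde v(t)\|_2\le\|\tilde r(t)\|_2$. If $\psi,W$ are supported in a small ball in $\Sigma$, adding the triple preserves (1) and Darcy's law.

For $\hat z$ as in Lemma 8 and a cutoff $\chi$, put $\phi=\xi\cdot(x-t\hat m)$. Then, uniformly as $\lambda\to\infty$,
$$\mathcal L\Big(-\lambda^{-2}\chi\cos\lambda\phi,\ \ \lambda^{-1}\chi\sin(\lambda\phi)\,(\hat m\otimes\xi-\xi\otimes\hat m)\Big)=\chi\cos(\lambda\phi)\,\hat z+O(\lambda^{-1}).\tag{15}$$

Call a nonempty open set $O\Subset U$ a *piece* if it has diameter less than $1/2$ and its boundary lies in finitely many space-time spheres. The $h$-neighbourhood of a sphere has time slices of measure $O(h)$, uniformly in time. Hence there are cutoffs in $C_c^\infty(O;[0,1])$ that equal $1$ except on a subset of $O$ with uniformly small time slices.

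**Lemma 9.** *Let $O$ be a piece. There are fields $\mathcal L(\psi_k,W_k)$, with $\psi_k,W_k\in C_c^\infty(O)$, that converge in $C_t(L^2\times L^2\times L^1)$ to some $\tilde z$ with the following property. For every $t$, the field $(r,v,m)=\bar z+\tilde z$ satisfies $r\in\{\rho_-,\rho_+\}$ and $m=rv$ a.e. in $O_t$.*

*Proof.* Let $L=\max_{\overline O}(\rho_+-\rho_-)$. Starting from $z_0=\bar z$, we construct continuous strict fields $z_k=(r_k,v_k,m_k)=\bar z+\mathcal L(\psi_k,W_k)$. Put
$$E_k(t)=\int_{O_t}A(X,r_k)\,dx,\qquad E_k^*=\sup_tE_k(t)>0.$$

By Lemma 8, continuity and compactness, we can cover $\overline O$ by finitely many balls with the following properties. The $i$-th ball has a direction $\hat z_i$ and an amplitude $h_i$. On its closure, $z_k+s\hat z_i$ is strict for $|s|\le h_i$, and $A(X,r_k)\le4Lh_i$.

Intersect each ball with $O$ and remove the closures of the preceding balls. This splits $O$ into disjoint pieces, up to finitely many spheres. In the $i$-th piece, add the wave (15) with amplitude $h_i\chi_i$, where $\chi_i$ is a cutoff as above. For large $\lambda$, the resulting field $z_{k+1}$ is strict.

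We have the identity
$$A(X,r+s)=A(X,r)+A'(X,r)s-s^2.\tag{16}$$
Each phase has a nonzero spatial frequency. The time slices of each amplitude form a compact family in $L^1$. So the Riemann–Lebesgue lemma applies uniformly in $t$, and as $\lambda\to\infty$,
$$E_{k+1}(t)\to E_k(t)-\frac12\sum_ih_i^2\int\chi_i^2\,dx .$$
The subtracted term is at least $(32L^2)^{-1}\int_{O_t}A(X,r_k)^2$, up to a cutoff error that can be made uniformly small. By Cauchy–Schwarz, this quantity is at least $cE_k(t)^2$, with $c=c(O,L)>0$.

Decrease $c$ so that $E\mapsto E-cE^2$ is increasing on $[0,E_0^*]$. Choosing first the cutoffs and then $\lambda$, we obtain
$$E_{k+1}^*\le E_k^*-\tfrac c2(E_k^*)^2,\qquad \sup_t\Big|\int_{O_t}A'(X,r_j)(r_{k+1}-r_k)\,dx\Big|\le2^{-k}\quad(j\le k).$$
Thus $E_k^*\to0$. For $k>j$, identity (16) gives
$$\|r_k(t)-r_j(t)\|_2^2=E_j(t)-E_k(t)+\int_{O_t}A'(X,r_j)(r_k-r_j)\le E_j^*+2^{1-j}.$$
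Hence $r_k-\bar\rho$, and with it $v_k-\bar v$, converges in $C_tL^2$. On $O$ we have $|m_k-r_kv_k|\le A(X,r_k)$, which tends to zero in $L^1(O_t)$ uniformly in $t$. So $m_k-\bar m$ converges in $C_tL^1$. The limit satisfies $A=0$ and $m=rv$ on every slice. ∎

## 7. Proof of the Theorem

Cover $U$ by countably many small balls compactly contained in $U$. From each ball remove the closures of its predecessors. This gives disjoint pieces $O^i$ whose slices cover every $U_t$ up to a null set. Let $\tilde z^i=(\tilde r^i,\tilde v^i,\tilde m^i)$ be given by Lemma 9, and define
$$(\rho,v,m)=\bar z+\sum_i\tilde z^i .$$

**The equations.** The summands vanish outside disjoint sets of diameter less than one. They satisfy $|\tilde r^i|\le\rho_+-\rho_-$ and $\|\tilde v^i(t)\|_2\le\|\tilde r^i(t)\|_2$. Let $(\rho^N,v^N,m^N)$ be the partial sums. Then $\rho^N$ and $v^N$ are bounded in $L^\infty_tL^2_{\rm loc}$, and they converge in $L^2_{\rm loc}$ at every time. By Proposition 7 and Lemma 9,
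$$|m^N-\rho^Nv^N|\le a(\bar\rho)\,1_{\bigcup_{i>N}O^i}.$$
Dominated convergence gives (1) with $m=\rho v$. Darcy's law passes to the limit at each time, since (V1) controls the relevant norm or seminorm of the velocities.

**Properties 1–3.** In (A) and (B), $[\rho_-,\rho_+]\subset[0,1]$, which gives property 1.

For two-valued data, $\gamma\equiv1$, so $\rho_-=0$ and $\rho_+=1$. Lemma 9 and Proposition 7(a) then give property 2.

In (C),
$$|\rho|\le(1+\gamma_0)|\bar\rho|\le(1+\gamma_0)(1+\gamma_0^2)|\theta|.$$
Lemma 1 gives property 3 when $\gamma_0$ is small.

**Continuity in time.** For $\varphi\in C_c^\infty(\Omega)$, the functions $t\mapsto\int\rho^N\varphi$ are continuous, and by (1) they are uniformly Lipschitz. Hence $\rho$ is weakly continuous, with $\rho(0)=\rho_0$.

Fix $t_0\ge0$. We have $|\rho|\le1$ in (A) and (B), and $|\rho|\le2|\bar\rho|$ in (C). It therefore suffices to prove that $\rho(t)\to\rho(t_0)$ locally in measure.

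On a compact subset of $O^i_{t_0}$, we have $\rho=\bar\rho+\tilde r^i$ for $t$ near $t_0$. Both terms are strongly continuous.

Outside $U_{t_0}$, we have $\rho(t_0)=\bar\rho(t_0)$ and $\gamma(t_0)a(\bar\rho(t_0))=0$ a.e. There are three cases.

- In (C), $|\rho-\bar\rho|\le\gamma|\bar\rho|$, which tends to zero on this set.
- In (A) or (B) with $\gamma(t_0)=0$, we have $|\rho-\bar\rho|\le\gamma(t)\to0$.
- In (A) or (B) with $\gamma(t_0)>0$, we have $\rho(t_0)\in\{0,1\}$ on this set. Weak convergence of $[0,1]$-valued functions to an indicator function is strong in $L^1_{\rm loc}$.

Thus $\rho\in C([0,\infty);L^2_{\rm loc})$, and the Theorem is proved. ∎
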